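# Equation of state at the generic superfluid–Mott-insulator transition without expansion in the hopping amplitude

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the zero-temperature equation of state at the density-driven Mott transition of the three-dimensional Bose-Hubbard model. No approximation is made, and $t/U$ need not be small. The only hypothesis is that the Mott insulator has a charge gap. We prove that a density $\rho$ of particles or holes costs an energy density $\frac12 g\rho^2[1+o(1)]$ beyond the chemical-potential term, with $0<g<\infty$. The constant $g$ is the zero-momentum four-point vertex of the undoped insulator, usually written $4\pi a^*/m^*$. It also fixes the finite-volume energy of any given number of quasi-particles. The transition is therefore continuous, with the exponent of the dilute Bose gas, wherever the lobe has a finite width. We verify the hypothesis for all $t/U$ below the mean-field lobe tip, so that the result is unconditional in that range.

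## I. Introduction

To leading order in the density $\rho$, the ground-state energy density of a three-dimensional Bose gas is $2\pi a\rho^2/m$. This is a theorem [1], as is the Lee-Huang-Yang correction [2]. The leading term has recently been established for the Bose-Hubbard model at vanishing density [3]. In these works the bosons are added to the vacuum, and the scattering length $a$ comes from a two-body problem.

In an optical lattice, bosons can also be added to or removed from a Mott insulator [4]. Fisher *et al.* argued that the resulting transition is in the universality class of the dilute Bose gas [5]. Rançon and Dupuis [6] made this quantitative. They predicted that the singular part of the pressure is $m^*\delta\mu^2/8\pi a^*$ to leading order, where $m^*$ and $a^*$ are read off the vertices at the quantum critical point (QCP). They supported this with a truncated nonperturbative renormalization-group calculation. The strong-coupling random-phase approximation gives the same form with a different $a^*$ [7].

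Neither approximation is controlled. At intermediate coupling the insulator is far from a product state. It is then not evident that the quasi-particles have a finite interaction constant, or that they repel each other. The rigorous treatments of the Mott transition known to us are expansions in $t/U$, which locate the transition line to lowest order [8].

In this paper we prove the leading-order prediction of Ref. [6] at every coupling for which the insulator has a charge gap. The result is stated in Sec. II. Section III adapts to the Bose-Hubbard model several methods from the theory of ferromagnets. In Sec. IV we construct the quasi-particles, obtain their interaction constant, and deduce the equation of state. Four technical arguments are given in the appendices.

## II. The generic Mott transition

In this section we fix the notation and state the result.

### A. Definitions

The Hamiltonian is

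$$H=-t\sum_{\langle x,y\rangle}(b_x^\dagger b_y+{\rm h.c.})+\frac U2\sum_x n_x(n_x-1),\qquad t,U>0. \tag{1}$$

We use periodic cubic lattices $\Lambda_m$ with $V=2^m$ sites. The lattice $\Lambda_{m+1}$ is obtained by doubling a shortest side $L$ of $\Lambda_m$, so that $V\asymp L^3$. For each particle number $N$, the ground state is unique, positive in the occupation basis, and translation invariant. Its energy is $E(N)$, and $e(\nu)=\lim E(\nu V)/V$.

Fix an integer $\bar n\ge1$. Let $\Omega$ be the ground state with $N=\bar nV$, and let $\mu_m^\pm=\pm[E(\bar nV\pm1)-E(\bar nV)]$. Our hypothesis is the existence of a charge gap:

$$\mu_m^+-\mu_m^-\ge\Delta>0\quad\text{for all large }m. \tag{2}$$

Appendix D proves (2) for

$$6t/U<2\bar n+1-2\sqrt{\bar n^2+\bar n}. \tag{3}$$

For $\bar n=1$ this is $t/U<0.0285\ldots$. Monte Carlo simulations find a gap up to the lobe tip at $t/U\simeq0.0341$ [9].

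We write the proofs for particle doping and set $\mu_m=\mu_m^+$. For holes one uses $\mu_m^-$, exchanges $b$ with $b^\dagger$, and lets $K$ count holes. The three places where holes need a further remark are indicated. Let

$$\mathcal H=H-E(\bar nV)-\mu(N-\bar nV),$$

with $\mu=\mu_m$ unless stated otherwise. Its lowest eigenvalue in the sector $N=\bar nV+K$ is $\mathcal E_K$, so $\mathcal E_0=\mathcal E_1=0$. The ground state of the sector $K=1$ is $\psi$. With $B=V^{-1/2}\sum_xb_x$, we define

$$A_K(\tau)=\frac1{K!}\langle\Omega|B^Ke^{-\tau\mathcal H}B^{\dagger K}|\Omega\rangle,\qquad u(\tau)=V\Big[1-\frac{A_2(\tau)}{A_1(\tau)^2}\Big], \tag{4}$$

and the quasi-particle weight $Z_m=|\langle\psi|B^\dagger|\Omega\rangle|^2$.

Constants $c,C$ may depend on $t,U,\bar n,\Delta$ and on a fixed $K$. We write $X\lesssim Y$ for $X\le C(\ln V)^CY$. A number, vector or operator is *negligible*, written $O_\infty$, if its norm is smaller than every power of $1/V$. We set $\ell_0=(\ln V)^2$ and $\tau_m=L^{1/2}$.

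### B. Main result

**Theorem.** *Assume (2). On each side of the Mott lobe, the limits $\mu_c=\lim\mu_m$ and $Z=\lim Z_m\ge1$ exist, and there is a constant $0<g<\infty$ such that*

$$\lim_{\tau\to\infty}\lim_{m\to\infty}\frac{u(\tau)}{\tau}=g, \tag{5}$$

$$\lim_{m\to\infty}V\mathcal E_K=\frac g2K(K-1)\quad\text{for every }K\ge1, \tag{6}$$

$$e(\bar n\pm\rho)=e(\bar n)\pm\mu_c\rho+\frac g2\rho^2[1+o(1)]\quad\text{as }\rho\to0^+. \tag{7}$$

Equation (5) says that $g$ is the amputated zero-momentum four-point vertex at the QCP, multiplied by $Z^2$. This is how Ref. [6] defines $4\pi a^*/m^*$. Equation (6) is the Huang-Yang-Lüscher formula [10] for quasi-particles. With $\delta\mu=\mu-\mu_c$, the Legendre transform of (7) gives the pressure and density on the doped side:

$$P=P_c+\bar n\,\delta\mu+\frac{\delta\mu^2}{2g}[1+o(1)],\qquad \nu-\bar n=\frac{\delta\mu}{g}[1+o(1)]. \tag{8}$$

## III. Zeros and loops

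In this section we collect the exact inequalities used later. Each has a counterpart in spin systems, which we cite, and we derive the bosonic version.

### A. Zeros of the generating function

We first prove a Lee-Yang property [11]. Represent states by polynomials, with $b_x^\dagger=z_x$ and $b_x=\partial_x$. A polynomial is *stable* if it has no zero when all its variables lie in the upper half-plane. We use three standard facts [12].

- The map $z_x^k\mapsto e^{-ck(k-1)}z_x^k$, with $c\geq 0$, preserves stability.
- If $Q(w,\xi)$ and $F(z)$ are stable, then $Q(-\partial_z,\xi)F(z)$ is stable or zero.
- Limits, identifications of variables and real specializations of stable polynomials are stable or zero.

Evolution under the hopping term is a linear substitution with nonnegative coefficients. By the Trotter formula, $e^{-\tau H}$ therefore preserves stability. Applying it to $(\sum z_x)^N$ and letting $\tau\to\infty$ shows that ground states are stable.

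The polynomial $e^{-\tau H}(1+\sum z_x)^M$, evaluated at $z_x=\xi$, has real zeros. Newton's inequalities for its coefficients show, as $\tau\to\infty$, that $E(N)$ is convex. Hence $\mathcal E_K$ is nonnegative and nondecreasing for $K\ge0$, and $\mathcal E_K\ge\Delta$ for $K<0$.

Next evaluate $\Omega(\partial)\,e^{-\tau\mathcal H}[(1+\sum z_x/M)^M\Omega(z)]$ at $z_x=\xi/V$, and let $M\to\infty$. For holes, evaluate instead $\Omega(\partial+\xi/V)\,e^{-\tau\mathcal H}\Omega(z+1)$ at $z=0$. We obtain a limit of polynomials with negative zeros, so by the Laguerre-Pólya theorem

$$\mathcal Z_\tau(\xi)\equiv\sum_K\frac{\xi^K}{K!}A_K(\tau)=e^{\pi_0A_1\xi}\prod_{j\ge1}(1+\pi_jA_1\xi).$$

Here $\pi_j\ge0$, $\sum_{j\ge0}\pi_j=1$ and $\sum_{j\ge1}\pi_j^2=u/V$.

Thus $A_K/A_1^K$ is the probability that $K$ independent samples from $\pi$ repeat no index $j\ge1$. Inclusion-exclusion and $\sum_{j\ge1}\pi_j^3\le(u/V)^{3/2}$ give

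$$1\ge\frac{A_K}{A_1^K}=1-\binom K2\frac uV+O\big((u/V)^{3/2}\big). \tag{9}$$

For $\xi>0$ we also have

$$\ln\mathcal Z_\tau(\xi)\ge A_1\xi-A_1^2\xi^2u/2V. \tag{10}$$

### B. Two replicas

We use a loop representation of the type introduced in Ref. [13], together with switching arguments in a duplicated system [14]. Take a red copy ($b$) and a blue copy ($b'$) of the model. With $s_x=n_x+n'_x$, the total interaction is

$$\frac U2\sum_xs_x(s_x-1)-U\sum_xn_xn_x'.$$

The hopping and the first term do not depend on color. In first quantization the second term is $-\frac U2\sum_{i<j}\delta_{x_i,x_j}|c\rangle\langle c|_{ij}$, where $|c\rangle=|{\rm red,blue}\rangle+|{\rm blue,red}\rangle$.

Expanding in the hopping and in this second term gives diagrams made of world lines, hops and *bars*. At a bar, two incoming lines of opposite colors are joined to each other, and so are two outgoing lines. The weight of a diagram is positive and independent of its coloring. We obtain $\Omega\otimes\Omega$ by evolving $\prod_x(b_x^\dagger b_x'^\dagger)^{\bar n}|0\rangle$ for a long time. Lines are therefore also joined in red-blue pairs at the time boundaries.

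Orient red lines upward in time and blue lines downward. A diagram then splits into oriented loops and open paths. A path starts at an inserted $b^\dagger$ or $b'$, and ends at an inserted $b$ or $b'^\dagger$. *Reversing a loop or a path does not change the weight.*

We may also mark a point of a line and orient both halves toward the mark. This inserts $S_x^-=b_x'^\dagger b_x$. Orienting them away from the mark inserts $S_x^+=b_x^\dagger b'_x$. A marked hop inserts $t\,b_y'^\dagger b_x$ or $t\,b_y^\dagger b_x'$. After such a reorientation, dropping all connectivity constraints gives an upper bound which is a product of a red and a blue correlation function.

Let $\langle\cdots\rangle$ be the time-ordered average in $\Omega$, and let $G(x,\tau)=\langle b_x(\tau)b_0^\dagger\rangle\ge0$. Reversing the path that starts at a given $b_i^\dagger$ yields Newman's Gaussian inequality [15]. For any product $X$ of field operators,

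$$0\le\langle b_i^\dagger X\rangle\le\sum_{b_j\in X}\langle b_jb_i^\dagger\rangle\,\langle X\setminus b_j\rangle. \tag{11}$$

By iteration, every correlation function is bounded by its Wick expansion.

For four operators $b_1,b_2,b_3^\dagger,b_4^\dagger$, let $D$ be the weight of the diagrams in which 3 is joined to 4, with the orientations of the open paths fixed. Then $G_{13}G_{24}$ is $D$ plus the weight of the pairing $(13)(24)$, and similarly for $G_{14}G_{23}$. Hence

$$\langle b_1b_2b_3^\dagger b_4^\dagger\rangle=G_{13}G_{24}+G_{14}G_{23}-2D,\qquad 0\le D\le\min(G_{13}G_{24},G_{14}G_{23}). \tag{12}$$

We call *source ensemble* the normalized measure with $B^\dagger B'^\dagger$ (points 3, 4) and $BB'$ (points 1, 2) inserted a time $\tau$ apart. In this ensemble

$$u(\tau)=V\,{\rm Prob}(3\leftrightarrow4). \tag{13}$$

### C. Green function of the Mott insulator

First take $\mu=\bar\mu=(\mu_m^++\mu_m^-)/2$. Then $G\le(\bar n+1)e^{-\Delta|\tau|/2}$, and convexity gives $\bar\mu\ge-6t$. The sum rule

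$$\langle[B,[\mathcal H,B^\dagger]]\rangle=2U\bar n-6t-\bar\mu\le2U\bar n$$

bounds $\|B^\dagger\Omega\|^2+\|B\Omega\|^2$, $|\mu_m^\pm|$ and the susceptibility $\chi=\sum_x\int G\,d\tau$, uniformly in $m$.

A path from $0$ to a site $x$ outside a cube $Q$ centered at $0$ contains a hop across the boundary of $Q$. Marking this hop gives a Simon-Lieb inequality [16]:

$$G(x,\tau)\le t\sum_{\substack{y\in Q,\,z\notin Q\\ |y-z|=1}}\int d\sigma\,\big[G(y,\sigma)G(x-z,\tau-\sigma)+G(z,\sigma)G(x-y,\tau-\sigma)\big].$$

Since $\chi\le C$, there is a cube of bounded size for which $t\sum\int[G(y,\sigma)+G(z,\sigma)]\,d\sigma\le\frac12$. Iterating, we find

$$G\le Ce^{-c(|x|+|\tau|)}\quad(\mu=\bar\mu),\qquad G\le\min\big(\bar n+1,\;Ce^{-c|x|+C|\tau|}\big)\quad(\mu=\mu_m). \tag{14}$$

By (12) and (14), $D$ is negligible unless its four points are within $C(\tau+\ell_0)$ of each other. Hence

$$u(\tau)\lesssim\tau^3\qquad(\tau\ge1). \tag{15}$$

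Finally, the equation of motion and the bound $\langle b_x^\dagger b_xb_x(\tau)\,b_0^\dagger\rangle\le2\bar nG(x,\tau)$ from (11) give

$$\partial_\tau G(x,\tau)\ge t\sum_{|y-x|=1}G(y,\tau)-CG(x,\tau)\qquad(\tau\ne0). \tag{16}$$

### D. Through strands

Let $\mathcal W_s=e^{-s(\mathcal H+\mathcal H')}$, acting in the sector $(K,K')$ of red and blue excess charges. Its diagrams live in a time slab of length $s$. A *through strand* is a path that joins the bottom of the slab to the top. The number of upward through strands minus the number of downward ones is $K-K'$.

In the sector $(K,0)$ with $K\ge0$, reverse a downward through strand. This bounds the diagrams that contain one, entry by entry, by $S^-\mathcal W_sS^+$, where $S^\pm=\sum_xS^\pm_x$. The intermediate sector is $(K+1,-1)$, so the norm is at most $CV^2e^{-\Delta s}$. In the sector $(1,1)$, reversing two downward strands leads similarly to $(3,-1)$. For $s\ge\ell_0/2$, and up to negligible operators, we conclude that

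$$\begin{gathered}\text{a slab in the sector }(K,0)\text{ has exactly }K\text{ through strands,}\\ \text{a slab in the sector }(1,1)\text{ has }0\text{ or }2.\end{gathered} \tag{17}$$

In the sector $(0,0)$, the diagrams without through strands are invariant under exchanging the colors at the bottom. They therefore annihilate $\Omega\otimes\Omega_1-\Omega_1\otimes\Omega$, where $\Omega_1$ is an excited eigenstate. Letting $s\to\infty$ shows that the gap above $\Omega$ at fixed $N$ is at least $\Delta$.

### E. Doubling the lattice

Regard $\Lambda_{m+1}$ as a red and a blue sheet over $\Lambda_m$. A hop across a fixed plane, the *seam*, then changes the color. The diagrams and their weights are those of two replicas. The only difference is that a loop crossing the seam an odd number of times has no coloring, instead of two.

Starting and ending with $N$ red-blue pairs, we obtain an analog of Ruozzi's inequality for graph covers [17]: $E_{m+1}(2N)\ge2E_m(N)$. Therefore, on every $\Lambda_m$,

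$$e(N/V)\ge E(N)/V. \tag{18}$$

In the insulator the difference is exponentially small. Appendix A proves the following.

**Locality.** *One has $E_{m+1}(2\bar nV)-2E_m(\bar nV)=O(e^{-cL})$. Consider a correlation function of at most four operators, located in a cube of side $L/10$ and a time interval of length $\tau_m$. At a common bounded $\mu$, its values on $\Lambda_m$ and $\Lambda_{m+1}$ differ by $O(e^{-cL})$.*

## IV. Universal thermodynamics near the Mott transition

In this section we study one quasi-particle, then two, then $K$, and finally a finite density.

### A. Quantum critical point

In the sector $K$, let $\mathcal T=e^{-s\mathcal H}$ with $s\ge\ell_0$, so that $\|\mathcal T\|\le1$. Define

$$\Pi=\frac1{K!}\sum_{x_1,\dots,x_K}b^\dagger_{x_1}\cdots b^\dagger_{x_K}|\Omega\rangle\langle\Omega|b_{x_1}\cdots b_{x_K}.$$

Let $\Pi_{\rm sep}$ be the same sum restricted to points at mutual distances at least $\ell_0$. We write $X\preceq Y$ if $Y-X$ is a matrix with nonnegative entries in the occupation basis, plus a negligible operator. The central estimate, proved in Appendix B, is

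$$\mathcal T^2\preceq\mathcal T\Pi\mathcal T,\qquad\mathcal T\Pi_{\rm sep}\mathcal T\preceq R\,\mathcal T^2,\qquad R=(C\ell_0^4)^K. \tag{19}$$

It compares the exact evolution with one that passes through the states $b^\dagger\cdots b^\dagger\Omega$.

We turn it into a spectral gap by an argument of Doeblin type.

**Gap criterion.** *Suppose that $\langle f,\mathcal T^2h\rangle\ge\kappa$ for all nonnegative unit vectors $f,h$ with $\langle f,\mathcal T^2f\rangle\ge\frac12$ and $\langle h,\mathcal T^2h\rangle\ge\frac12$. Then every eigenvalue $\lambda$ of $\mathcal T^2$, other than the largest, is at most $\max(\frac12,1-\kappa)$.*

Indeed, a real eigenvector for $\lambda$ changes sign. Its normalized positive and negative parts satisfy $\mathcal T^2f\ge\lambda f$ and $\mathcal T^2h\ge\lambda h$. If $\lambda\ge\frac12$, then $2\ge\langle f+h,\mathcal T^2(f+h)\rangle\ge2\lambda+2\kappa$. The same proof works within the translation-invariant subspace.

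*Zero momentum.* Take $K=1$, so that $\Pi_{\rm sep}=\Pi$. On translation-invariant vectors, $\mathcal T\Pi\mathcal T=|v\rangle\langle v|$ with $v=\mathcal TB^\dagger\Omega$. The first inequality in (19), evaluated in $\psi$, gives $Z_m\ge1-O_\infty$. It also gives $\langle f,v\rangle^2\ge\frac12-O_\infty$ for the vectors in the criterion. The second inequality then gives $\kappa=1/(3R)$.

Take $s=\ell_0$ and set $\ell=R\ell_0^2\lesssim1$, with $R$ evaluated at $K=1$. We obtain

$$e^{-\tau\mathcal H}B^\dagger\Omega=\sqrt{Z_m}\,\psi+O_\infty\qquad(\tau\ge\ell). \tag{20}$$

*Nonzero momentum.* Now take $s=\ell$. Let $\phi$ be a unit eigenvector of $\mathcal T^2$ with momentum $k\ne0$ and eigenvalue $\lambda\ge\frac12$. By (19) and (20), entry by entry,

$$|\phi|\le2\mathcal T^2|\phi|\le C\sqrt V\,\psi+O_\infty.$$

Thus $\phi=F\psi+O_\infty$ for a function $F$ of the occupation numbers with $|F|\le C\sqrt V$. For a symmetric matrix $X$, consider the Dirichlet form

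$$\mathcal D_X=\tfrac12\sum_{\alpha,\beta}X_{\alpha\beta}\psi_\alpha\psi_\beta|F_\alpha-F_\beta|^2=\langle|F|^2\psi,X\psi\rangle-\langle F\psi,XF\psi\rangle.$$

It is monotone under $\preceq$, up to negligible errors. Up to such errors, $\mathcal D_{\mathcal T^2}=1-\lambda$ and $\mathcal D_{\mathcal T\Pi\mathcal T}\ge Z_m-\hat G(k,2\ell)$. Therefore

$$R(1-\lambda)\ge\sum_xG(x,2\ell)(1-\cos k\cdot x)-O_\infty\ge c|k|^2.$$

The last step follows from (16). That inequality shows that $G(\cdot,2\ell)$ dominates a constant times the convolution of $G(\cdot,2\ell-1)$ with a unit-time random walk. For holes, (16) is used at negative times, and $2\ell-1$ becomes $2\ell+1$.

All energies at momentum $k$ are thus $\gtrsim|k|^2$. Since $\hat G(k,0^+)\le\hat G(0,0^+)\le C$, a Fourier sum gives

$$\sup_xG(x,\tau)\lesssim\tau^{-3/2}+V^{-1},\qquad G(x,\tau)=Z_m/V+O_\infty\ \text{ for }\tau\ge L^{5/2}. \tag{21}$$

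Finally, compare $A_1(\tau_m/2)$ and $A_1(\tau_m)$ on $\Lambda_m$ and $\Lambda_{m+1}$, using locality, (14) and (20). This shows that $\mu_m$ and $Z_m$ change negligibly on doubling. Hence

$$\mu_m=\mu_c+O_\infty,\qquad Z_m=Z+O_\infty,\qquad E(\bar nV)/V=e(\bar n)+O_\infty. \tag{22}$$

### B. Interaction constant

The vector $\Psi=\psi\otimes\psi$ is invariant under $\mathcal W_s$. It therefore defines a stationary probability measure on slab diagrams in the sector $(1,1)$. Call a slab *cut* if it has no through strand. Let $p(\tau)$ be the probability that a slab of length $\tau$ is cut; it is nondecreasing in $\tau$.

We repeatedly use a *gluing property*. Suppose that two uncut slabs overlap in a slab of length at least $\ell$. By (17), except on a negligible event, the overlap has exactly two through strands. The through strands of both slabs contain these two, so the union is uncut.

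*Relation to $u$.* We claim that

$$|Vp(\tau)-u(\tau+2\ell)|\lesssim1\qquad(2\ell\le\tau\le V). \tag{23}$$

Place the sources at times $-\ell$ and $\tau+\ell$. By (20), the slab $[0,\tau]$ has the stationary law up to a negligible error. If it is cut, then $3\leftrightarrow4$.

Conversely, suppose that it is uncut. Suppose also that 3 and 4 are not joined before time $\ell$, and that 1 and 2 are not joined after time $\tau-\ell$. Gluing in $[0,\ell]$ and $[\tau-\ell,\tau]$ then connects 3 and 4 to 1 and 2. By (20), the probability of each of the two excluded events is independent of $\tau\ge\ell$, up to $O_\infty$. Setting $\tau=\ell$ bounds it by $u(3\ell)/V+O_\infty\lesssim1/V$. Together with (13), this proves (23).

In particular, $p(2\ell)$ and $p(3\ell)$ are $\lesssim1/V$.

*Repeated collisions are rare.* For $w=2\ell$ or $3\ell$, and $10\ell\le\tau\le V$, we claim that

$${\rm Prob}\big([0,w]\text{ and }[\tau,\tau+w]\text{ are cut}\big)\lesssim Vp(w)^2\big(\tau^{-3/2}+V^{-1}\big)+O_\infty. \tag{24}$$

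Let $\Upsilon\ge0$ be the result of applying the cut part of $\mathcal W_w$ to $\Psi$. Then $\langle\Psi,\Upsilon\rangle=p(w)$, and the probability in (24) equals $\langle\Upsilon,\mathcal W_{\tau-w}\Upsilon\rangle$. Using (19) at both ends of the evolution, with $v_x=e^{-\ell\mathcal H}b_x^\dagger\Omega$, we have

$$e^{-(\tau-w)\mathcal H}\preceq\sum_{x,y}|v_x\rangle\,G(x-y,\tau-w-2\ell)\,\langle v_y|.$$

The function $d(x-x')=\langle v_x\otimes v_{x'},\Upsilon\rangle$ is nonnegative. By (20), $\sum_rd(r)=Z_mp(w)+O_\infty$. The probability is therefore at most

$$V\Big[\sum_rd(r)\Big]^2A_1\,\sup_xG(x,\tau-w-2\ell)+O_\infty,$$

and (21) gives (24).

*Linear growth.* Let $\tau$ be a multiple of $\ell$. Consider the slab $[\ell,\tau+\ell]$ and its extensions by $\ell$ in each time direction. By gluing, the doubly extended slab is cut exactly when one of the singly extended slabs is cut. Up to $O_\infty$, the quantity

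$$2p(\tau+\ell)-p(\tau)-p(\tau+2\ell)$$

is thus the probability that both single extensions are cut while the original slab is not. By gluing again, this requires $[0,2\ell]$ and $[\tau,\tau+2\ell]$ to be cut.

By (24), successive slopes $V[p(\tau+\ell)-p(\tau)]/\ell$ therefore differ by $\lesssim\tau^{-3/2}+V^{-1}$. The first term is summable, which is where the dimension enters. Let $\gamma_m$ be the slope at $\tau\simeq L^2$. Summing twice and using (23), we obtain

$$|u(\tau)-\gamma_m\tau|+|Vp(\tau)-\gamma_m\tau|\lesssim\tau^{1/2}+\tau^2/V\qquad(4\ell\le\tau\le V/2). \tag{25}$$

By (12) and locality, $u(\tau)$ changes negligibly on doubling when $\tau\le\tau_m$. Taking $\tau=\tau_m$ in (25) gives $|\gamma_{m+1}-\gamma_m|\lesssim L^{-1/4}$. Hence $\gamma_m$ has a finite limit $g$, and

$$|\gamma_m-g|\lesssim L^{-1/4}. \tag{26}$$

For a given large $\tau$, choose $m$ with $\tau\le\tau_m\le2\tau$ and apply locality to all later doublings. In the infinite volume this gives

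$$A_1(\tau)\to Z,\qquad u(\tau)=g\tau+O(\tau^{1/2}\ln^C\tau)\qquad(\tau\to\infty), \tag{27}$$

which proves (5). Appendix C shows that $\gamma_m\gtrsim1$. With (26), this implies $g>0$.

### C. Finite number of quasi-particles

Fix $K\ge2$ and take $s=L^{5/2}$. Define a map $\Phi$ into $\ell^2(\Lambda_m^K)$ by

$$(\Phi f)(x_1,\dots,x_K)=\langle\Omega|b_{x_1}\cdots b_{x_K}\mathcal Tf\rangle/\sqrt{K!}.$$

Then $\Phi^\dagger\Phi=\mathcal T\Pi\mathcal T$. By (11) and (21), ${\rm Tr}\,\Phi\Phi^\dagger\le Z^K+o(1)$. For the normalized constant function $e_0$, Eqs. (9) and (25) give

$$\langle e_0,\Phi\Phi^\dagger e_0\rangle=A_K(2s)=Z^K-o(1).$$

The component of $\Phi$ orthogonal to $e_0$ therefore has norm $o(1)$.

For a vector $f$ as in the gap criterion, (19) gives $\|\Phi f\|^2\ge\frac12-O_\infty$. Since $\Phi f\ge0$, we have $\Phi f=c_fe_0+o(1)$ with $c_f\ge2^{-1/2}-o(1)$. Configurations that are not separated carry a fraction $\lesssim1/V$ of $\|e_0\|^2$. Thus $\langle f,\mathcal T\Pi_{\rm sep}\mathcal Th\rangle\ge\frac13$, and the criterion holds with $\kappa=1/(4R)$.

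It follows that $A_K(\tau)$ is a constant times $e^{-\tau\mathcal E_K}$, up to $O_\infty$, for $\tau\ge L^{11/4}$. At $\tau=L^{11/4}$, Eqs. (9), (20) and (25) give

$$V\mathcal E_K=\frac V\tau\ln\frac{A_K(\tau)}{A_K(2\tau)}+O_\infty=\binom K2\frac{u(2\tau)-u(\tau)}{\tau}+o(1)=\binom K2g+o(1).$$

This is (6).

### D. Equation of state

Let $\varepsilon(\rho)=e(\bar n+\rho)-e(\bar n)-\mu_c\rho$. It is the limit of $\mathcal E_{\rho V}/V$, so it is nonnegative and nondecreasing.

*Lower bound.* Fix an integer $K_0$. For small $\rho$, choose $m$ with $K_0\le\rho V<2K_0$, and set $K=\lfloor\rho V\rfloor$. By (18) and (22),

$$\varepsilon(\rho)\ge\varepsilon(K/V)\ge\mathcal E_K/V-O_\infty.$$

Equation (6) then gives

$$\liminf_{\rho\to0}\frac{\varepsilon(\rho)}{\rho^2}\ge\frac g2\,\frac{K_0(K_0-1)}{(K_0+1)^2}.$$

We now let $K_0\to\infty$.

*Upper bound.* Fix $0<\eta<1$. Set $\tau=\eta^2/(2g\rho)$ and $\tau_0=\sqrt\tau$, and choose $\xi$ so that $\xi A_1(\tau_0)=\rho V$. The spectral theorem and (9) give $A_K(\tau)\le e^{-(\tau-\tau_0)\mathcal E_K}A_1(\tau_0)^K$. The lower-tail bound for a Poisson variable of mean $\rho V$ then yields

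$$e^{-\rho V}\mathcal Z_\tau(\xi)\le e^{-\eta^2\rho V/2}+\exp\big[-(\tau-\tau_0)\mathcal E_{\lceil(1-\eta)\rho V\rceil}\big].$$

On the other hand, (10) gives

$$e^{-\rho V}\mathcal Z_\tau(\xi)\ge\exp\Big\{-\rho V\Big[1-\frac{A_1(\tau)}{A_1(\tau_0)}+\frac{\rho\,u(\tau)}2\Big]\Big\}.$$

Let $m\to\infty$ and then $\rho\to0$. By (27), the square bracket tends to $\eta^2/4$. This is smaller than $\eta^2/2$, so the second term of the upper bound dominates. Therefore

$$\varepsilon\big((1-\eta)\rho\big)\le\frac g2\rho^2[1+o(1)].$$

Letting $\eta\to0$ completes the proof of (7), and of the theorem.

## V. Conclusion

We have shown that a charge gap is enough to force dilute-Bose-gas behavior at the generic Mott transition in three dimensions. The quasi-particles repel each other with a finite strength. A single constant, defined in the undoped insulator, governs both their few-body energies and the equation of state. A first-order transition and an anomalous exponent are excluded on both sides of every lobe. This holds unconditionally in the range (3), and beyond it for as long as the gap (2) is open.

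Equations (5) and (6) define $4\pi a^*/m^*$ without reference to an approximation scheme. A Monte Carlo evaluation of the three energies in $V\mathcal E_2$ would provide a direct benchmark for the estimates of Refs. [6,7].

The theorem concerns the leading order at zero temperature. It does not give a closed form for $g$ or determine $m^*$ separately. It also does not cover the Lee-Huang-Yang term, the condensate density or the finite-temperature predictions of Ref. [6]. The estimates are not uniform as $\Delta\to0$, where the multicritical point takes over.

## Appendix A: Finite-size corrections

We prove the locality statement of Sec. III E. We work at $\mu=\bar\mu$, since passing to another bounded $\mu$ costs only a factor $e^{C\tau_m}$. Let $X$ be the product of operators, with times in $[0,\tau]$. Place the seam at a distance at least $L/5$ from it.

Represent $\Omega\otimes\Omega$ by diagrams at negative times, with a factor 2 for each closed loop. Color the arcs ending at time 0 according to the rule of the doubled lattice. This defines a vector $\Theta$ on $\Lambda_{m+1}$, after passing to a subsequence as the time boundary recedes.

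Compare the average of $X$ in $\Theta$, with $X$ in the red sheet and energies measured from $2E_m(\bar nV)$, with the red average of $X$ on $\Lambda_m$. The two sums differ only by diagrams of two kinds.

1. *An open path crosses the seam.* We mark that hop.
2. *A loop meets the slab $[0,\tau]$ and winds around the lattice.* We mark a point where it crosses time $0$ or $\tau$, or else a hop inside the slab. We mark a second hop in a plane at distance at least $L/5$ from both the first mark and $X$.

Reorient the lines so that each mark changes the color. Each replica then has exactly one operator at the distant hop. By (11) and (14), the total weight is $O(e^{-cL})$, including the sums over the positions and times of the marks.

Taking $X=1$ with $\tau=0$ and $\tau=1$, we find that $\langle\Theta,\Theta\rangle$ and $\langle\Theta,e^{-[H-2E_m(\bar nV)]}\Theta\rangle$ both equal $1+O(e^{-cL})$. On $\Lambda_{m+1}$ we have $H\ge2E_m(\bar nV)$ in this sector, with a gap at least $\Delta$ above the ground state (Secs. III D and III E). Hence the ground-state energy is $2E_m(\bar nV)+O(e^{-cL})$, and $\Theta$ is within $O(e^{-cL})$ of the ground state. The operators and evolutions in $X$ have norms at most $V^Ce^{C\tau_m}$, so the statement follows.

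## Appendix B: Comparison of the two evolutions

We prove (19). Let $J$ exchange the two replicas. Taking matrix elements with the blue replica in $\Omega$ at both ends, we have

$$\mathcal T^2=\langle\mathcal W_s\mathcal W_s\rangle_{\rm blue},\qquad\mathcal T\Pi\mathcal T=\frac1{K!}\langle\mathcal W_sJ(S^-)^K\mathcal W_s\rangle_{\rm blue}.$$

By (17), we may assume that each of the two slabs has exactly $K$ through strands. Fix the uncolored diagrams in both slabs and the colors at the two outer boundaries. At the middle time, the $2K$ through strands are joined in pairs by $K$ paths. Let $X_i\ge1$ be the number of times that the $i$th path crosses the middle time. The remaining lines that meet the middle time form $q$ closed loops.

In $\mathcal T^2$, the number of colorings is $2^q$ if every path joins a lower strand to an upper one. We call such a diagram *straight*. Otherwise the number is zero.

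In $\mathcal T\Pi\mathcal T$, all $2K$ strands point toward the middle time. Each path must carry exactly one $S^-$, at any of its crossings, and the loops carry none. The number of colorings is $2^q\prod_iX_i$. This proves the first inequality.

For the second inequality, we show that two classes of diagrams are negligible. Powers of $V$, such as the trivial bound on $\prod_iX_i$, can be ignored.

*Diagrams that are not straight.* There are $j\ge1$ paths joining two lower strands and $j$ paths joining two upper strands. Orient all through strands upward. Keep the $S^-$ marks on the first group, turn the marks on the second group into $S^+$, and erase the others. The blue factor is now an equal-time average of $j$ operators $b'^\dagger$ and $j$ operators $b'$. In $\Pi_{\rm sep}$ these are at mutual distances at least $\ell_0$. The factor is negligible by (11) and (14), while the red operator has norm at most $V^C$.

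*Straight diagrams with $\prod_iX_i>R$.* Either one path has two crossings $x,y$ at distance at least $\ell_0$, or some site holds more than $\ell_0$ particles of one color at the middle time.

In the first case, reverse the segment between the two crossings. This inserts $S_y^+S_x^-$, whose blue factor $G(x-y,0)$ is negligible.

In the second case, let $P$ be the projector on $n_z>\ell_0$. The first inequality of (19), used with $s/2$, gives

$$\|P\mathcal T\|\le V^C\max_{x_1,\dots,x_K}\|Pe^{-s\mathcal H/2}b^\dagger_{x_1}\cdots b^\dagger_{x_K}\Omega\|+O_\infty.$$

By (11) and (14), the expectation of $b_z^{\dagger j}b_z^j$ in the vector $e^{-s\mathcal H/2}b^\dagger_{x_1}\cdots b^\dagger_{x_K}\Omega$ is at most $(j+K)!\,(\bar n+1)^{j+K}$. Markov's inequality with $j=\lfloor\ell_0/4(\bar n+1)\rfloor$ shows that $\|P\mathcal T\|$ is negligible. The same bound applies to $\|P\Omega\|$, which covers the blue particles.

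All remaining diagrams are straight and satisfy $\prod_iX_i\le R$. This proves the second inequality.

## Appendix C: Positivity of the interaction constant

We prove that $\gamma_m\gtrsim1$. We show first that two quasi-particles can meet, and then that their meetings produce cut slabs.

### 1. Amplitude at contact

Define

$$\varphi_\tau(r)=\frac{V}{2A_1(\tau)^2}\langle\Omega|b_0b_re^{-\tau\mathcal H}B^{\dagger2}|\Omega\rangle.$$

By (12), $0\le\varphi_\tau\le1$ and $\sum_r[1-\varphi_\tau(r)]=u(\tau)$. With $F_r=V^{-1/2}\sum_xb_x^\dagger b_{x+r}^\dagger\Omega$, we have

$$\langle F_r,e^{-\tau\mathcal H}B^{\dagger2}\Omega\rangle=2A_1^2\varphi_\tau(r)/\sqrt V.$$

For $4\ell\le\tau\le L^2$, Eqs. (11) and (21) give $\|e^{-\tau\mathcal H}F_r\|^2\lesssim\tau^{-3/2}$. For $\tau\le\tau'\le3\tau$, Eq. (25) gives

$$\|(e^{-\tau\mathcal H}-e^{-\tau'\mathcal H})B^{\dagger2}\Omega\|^2=2[A_2(2\tau)-2A_2(\tau+\tau')+A_2(2\tau')]\lesssim\tau^{1/2}/V.$$

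By the Cauchy-Schwarz inequality, $|\varphi_{2\tau}(r)-\varphi_{\tau+\tau'}(r)|\lesssim\tau^{-1/2}$. Thus $\varphi_\tau(r)$ varies by $\lesssim L^{-1/4}$ on the interval $I_m=[\tau_m/2,2\tau_m]$. By locality, $\varphi_{\tau_m}(r)$ changes negligibly on doubling if $|r|\le L/20$. These errors are summable in $m$.

On one sufficiently large lattice, choose $r$ with $|r|\le L/20$ and $\varphi_{\tau_m}(r)\ge\frac34$. This is possible because $u(\tau_m)\lesssim L^{1/2}$. For this fixed $r$, we then have $\varphi_\tau(r)\ge\frac12$ on $I_m$ for all larger $m$.

The equation of motion and (11) show that $\tilde\varphi=A_1^2\varphi$ satisfies, for every $y$,

$$\partial_\tau\tilde\varphi_\tau(y)\ge2t\sum_{|y'-y|=1}\tilde\varphi_\tau(y')-C\tilde\varphi_\tau(y)-C\tilde\varphi_\tau(0).$$

For holes, $\partial_\tau$ is replaced by $-\partial_\tau$. Integrating over a unit time interval gives $\sup_{I_m}\varphi_\tau(0)\ge c>0$, with $c$ independent of $m$. Since $\varphi_\tau(0)$ varies by $o(1)$ on $I_m$, we conclude that

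$$\varphi_\tau(0)\ge c/2\qquad(\tau\in I_m). \tag{C1}$$

### 2. Probability of a cut slab

Consider the source ensemble with sources at times $\pm\tau_m$. When $3\leftrightarrow4$, define $\mathcal N$ as a sum of two terms. The first is the number of bars between the two open paths during $[0,1]$. The second is the time that the two paths spend on a common site during $[0,1]$, counted over all pairs of lines. Otherwise set $\mathcal N=0$.

By (C1), for $\sigma\in[0,1]$,

$$\langle b_x^2(\sigma)B^{\dagger2}(-\tau_m)\rangle\,\langle B^2(\tau_m)b_x^{\dagger2}(\sigma)\rangle\ge c/V^2.$$

Take the first factor red and the second blue. In each diagram, four paths join the points 1, 2, 3, 4 to the four line ends at $(x,\sigma)$. Connect the two ends attached to 3 and 4, and connect the two ends attached to 1 and 2. The result is either a bar or two lines passing through $(x,\sigma)$.

In both cases we obtain a diagram of the source ensemble with a marked contribution to $\mathcal N$, and the weight changes by a bounded factor. Summing over $x$ and integrating over $\sigma$ gives $\langle\mathcal N\rangle\ge c/V$.

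We next show that $\langle\mathcal N^2\rangle\lesssim\langle\mathcal N\rangle+O_\infty$, by considering pairs of meetings at sites $x$ and $y$.

- If $|x-y|\ge\ell_0$, mark the path $3\leftrightarrow4$ with a color change at $x$, and the path $1\leftrightarrow2$ at $y$, so that all four sources are red. The blue operators then have net charges $\pm1$ at $x$ and $y$. These pairs are negligible by (11) and (14).
- If $|x-y|<\ell_0$, let $Y_z$ be the number of bars at site $z$ during $[0,1]$, plus $\int_0^1s_z^2\,d\sigma$. The $j$th factorial moment of the first term and the $j$th moment of the second are averages of $2j$ number operators. By (11) they are at most $V^C(Cj)^{2j}$. Taking $j\simeq\ell_0$ shows that $\max_zY_z\le\ell_0^3$, except on a negligible event. These pairs therefore contribute $\lesssim\langle\mathcal N\rangle+O_\infty$.

The Cauchy-Schwarz inequality now gives ${\rm Prob}(\mathcal N>0)\gtrsim1/V$.

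If $\mathcal N>0$, the path $3\leftrightarrow4$ contains two through strands of $[-\ell,0]$, and the path $1\leftrightarrow2$ contains two through strands of $[\ell,2\ell]$. By (17), there are no others, except on a negligible event. A through strand of $[-\ell,2\ell]$ would then belong to both paths, so this slab is cut. Hence $p(3\ell)\gtrsim1/V$.

### 3. Long slabs

Take $M=\lfloor\tau_m/3\ell\rfloor$ consecutive slabs of length $3\ell$ in $[0,\tau_m]$, and count those that are cut. The mean of this number is $Mp(3\ell)$. By (24), its second moment is $\lesssim Mp(3\ell)$. Therefore

$$p(\tau_m)\gtrsim Mp(3\ell)\gtrsim\tau_m/V.$$

Equation (25) then gives $\gamma_m\gtrsim1$.

## Appendix D: Mean-field bound on the gap

We adapt the differential inequality for the susceptibility of a ferromagnet [14]. In the two-replica representation, $t\,\partial_tG$ is the weighted sum of the number of red hops minus the number of blue hops. Closed loops do not contribute, because they can be reversed. The derivative is thus bounded by the number of red hops on the open path.

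Marking such a hop and summing over space and time gives $\partial_t\chi\le6\chi^2$, as long as $\mu_m^-<\mu<\mu_m^+$. At $t=0$, and for $U(\bar n-1)<\mu<U\bar n$,

$$\chi_0=\frac{\bar n+1}{U\bar n-\mu}+\frac{\bar n}{\mu-U(\bar n-1)}.$$

Hence $\chi\le\chi_0/(1-6t\chi_0)$ when $6t\chi_0<1$.

On a finite lattice, $\chi$ diverges when $\mu$ reaches $\mu_m^\pm$, because the particle and hole ground states have nonzero spectral weight. By continuity in $t$, the interval $(\mu_m^-,\mu_m^+)$ contains every such $\mu$ with $6t\chi_0<1$. This gives (2) with

$$\Delta=\sqrt{U^2-12(2\bar n+1)tU+36t^2}$$

throughout the range (3).
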